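# Secure Multi-Party Computation of Arbitrary Functions with Polynomial Communication over Quantum Links

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we study how much a few untrusted workers must communicate to compute an arbitrary function of $\ell$ private input bits with information-theoretic privacy. Gate-by-gate schemes, including the coded schemes for matrix polynomials, communicate in proportion to the circuit size, which is exponential in $\ell$ for most functions. For a constant number of workers, the best known bound for general functions is quasi-polynomial. We show that polynomial communication is enough if the workers can exchange qubits. Three workers, with no prior entanglement or correlated randomness, can compute every function with error $2^{-\kappa}$ using $\mathrm{poly}(\ell,\kappa)$ bits and qubits. No single worker learns anything, whatever it does with the qubits it receives. The scheme stores the value of the function in the entropy of a mixed state, and reads it by an interaction-free measurement that two workers enforce on each other. For classical links, we prove that the same bound follows from locally decodable codes with $O(\log \ell)$ queries, each generated in polynomial time.

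## I. Introduction

In secure multi-party computation (MPC), some sources hand a computation to a group of workers that must not learn the data. The scheme of Ben-Or, Goldwasser, and Wigderson (BGW) [2] does this with information-theoretic privacy, by evaluating a circuit on secret shares. Akbari Nodehi and Maddah-Ali [1] adapted this approach to arbitrary polynomials of massive matrices, and reduced the number of workers by coding. In both schemes, every multiplication gate triggers a new exchange of shares. Communication efficiency is among the open problems listed in [1].

The obstacle is that the communication follows the *circuit* of the function. Without privacy, it is enough to send the inputs to one worker, however complicated the function is. Whether privacy forces communication to depend on computational complexity is a question that goes back to 1990 [4], [7]. It is already open for three workers, one of which is curious.

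**Example 1.** Several hospitals hold records with $\ell$ bits in total. A research center wants the score that a public model assigns to these records. Every such model is a polynomial in the records, but it may have $2^{\Omega(\ell)}$ monomials and no short circuit. The workers have enough power to evaluate the model. Can they do so privately while exchanging only $\mathrm{poly}(\ell)$ symbols?

We show that the answer is yes when the links between the workers carry qubits. For classical links we do not reach an unconditional answer. There, we reduce the question to the existence of a family of codes.

The paper is organized as follows. Section II gives the model and Section III the known tools. Section IV states the results, and Section V explains the idea on a small case. Section VI introduces one-sided encoding. Section VII builds three procedures from it, and Section VIII combines them. Section IX treats classical links. The longer proofs are in the appendices.

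*Notation:* We write $[n]=\{1,\dots,n\}$, and $\log$ has base 2. The distance between two states is the trace distance, which for classical variables is the statistical distance. For $v\in\mathbb F_2^{2q}$, $P(v)$ is the corresponding Pauli operator on $q$ qubits.

### A. Related and Concurrent Results

Beaver, Feigenbaum, Kilian, and Rogaway [5], [6] obtained polynomial communication for every function, using about $\ell/\log\ell$ workers for each curious one. Ishai and Kushilevitz [7] related the case of few workers to private information retrieval (PIR) and locally decodable codes. Through this connection, matching-vector codes give subexponential communication [8]–[10]; see [11] for more servers. Quantum queries were first used to improve multi-server PIR in [14].

Two very recent papers are closest to this one. The first [12] gives private simultaneous messages for all functions, and two-server PIR on $2^\ell$ entries, with communication $2^{O(\log^2\ell)}$. This yields the quasi-polynomial bound for three workers. The second [13] achieves conditional disclosure of secrets with polynomial randomness and quantum communication. We take from [13] the idea of combining quantum messages with the interpolation identity of Lemma 1. In conditional disclosure, the receiver already knows the input, and only a separate secret is protected. Here the input itself must be hidden, for both values of the function.

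We also use several older ideas. Turning an entropy gap into a message that is either uniform or sparse comes from statistical zero knowledge [15], and is related to one-sided randomized encodings [16]. Our masking step is entropic encryption [17], [18]. The test in Section VII is the Zeno version [20] of the Elitzur–Vaidman measurement [19]. Labels and states are authenticated as in [21] and [22].

## II. Problem Setting

We use the network of [1]. There are $\Gamma$ sources, $N$ workers, and a master, connected by secure links. Source $\gamma$ holds $\mathbf X^{[\gamma]}\in\mathbb F^{m\times m}$, for a finite field $\mathbb F$. The master wants $\mathbf Y=\mathbf G(\mathbf X^{[1]},\dots,\mathbf X^{[\Gamma]})\in\mathbb F^{m\times m}$, where $\mathbf G$ is any public function. We write all the inputs as one string $x\in\{0,1\}^\ell$.

Local computation and storage are unrestricted, which is the case $k=1$ of [1]. The nodes initially share no randomness and no entanglement. The system has three phases.

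1. *Sharing:* Each source sends a classical message to each worker.
2. *Computation and communication:* The workers first run a classical stage. If the links are quantum, they then run a quantum stage.
3. *Reconstruction:* The workers send classical messages to the master.

Up to $t-1$ workers are curious. As in [1], they follow the protocol in the classical stage. In the quantum stage, they may deviate arbitrarily.

**Definition 1.** A scheme has *error* $\varepsilon$ if it meets three constraints.

1. *Correctness:* If all workers follow the protocol, the master obtains $\mathbf Y$ with probability at least $1-\varepsilon$.
2. *Privacy at the workers:* For any $t-1$ curious workers, any strategy, and any two inputs, the two final states of these workers are within distance $\varepsilon$.
3. *Privacy at the master:* If all workers follow the protocol, the master's view is within distance $\varepsilon$ of a distribution that depends only on $\mathbf Y$.

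The *communication* is the total number of bits and qubits sent.

**Remark 1.** A quantum protocol can order a worker to return a register without keeping a record of it. We do not rely on such forgetting. A curious worker may measure, keep, or replace any register.

## III. Preliminaries

**Fact 1 (BGW [2], [3]).** Let $N\ge 2t-1$. Consider a randomized Boolean circuit of size $S$ that receives $x$, and may give private outputs to the workers and take further private inputs from them. The workers can evaluate it with $S\cdot\mathrm{poly}(N)$ bits of communication. The view of any $t-1$ semi-honest workers can be simulated perfectly from their own inputs and outputs.

We call such a circuit the *coordinator*, and treat it as a trusted classical party. It must have polynomial size, so it cannot evaluate $\mathbf G$.

**Lemma 1 ([5]).** Let $h:\{0,1\}^n\to\{0,1\}$, $T\ge1$, and $J\ge nT+1$. Let $\mathbb K$ be the smallest field of characteristic 2 with more than $J$ elements, and fix distinct nonzero $\alpha_1,\dots,\alpha_J\in\mathbb K$. For $y\in\{0,1\}^n$ and independent uniform $\rho_1,\dots,\rho_T\in\mathbb K^n$, define the shares
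$$z_j=y+\alpha_j\rho_1+\dots+\alpha_j^T\rho_T .$$
Any $T$ shares are independent and uniform. Moreover, there are functions $G_j:\mathbb K^n\to\{0,1\}$, depending only on $h$, such that always
$$h(y)=G_1(z_1)\oplus\dots\oplus G_J(z_J).$$

*Proof.* The first claim is Shamir sharing. Let $\hat h$ be the multilinear extension of $h$. Along the sharing curve it has degree at most $nT$, so $h(y)=\sum_j c_j\hat h(z_j)$ for fixed interpolation coefficients $c_j$. Take $G_j(z)=\pi(c_j\hat h(z))$, where $\pi:\mathbb K\to\mathbb F_2$ is $\mathbb F_2$-linear and $\pi(1)=1$. ∎

**Fact 2 (stabilizer formalism [23], [24]).** Clifford operators and stabilizer states on $q$ qubits have canonical descriptions of $O(q^2)$ bits, up to phase. The Clifford group acts transitively on stabilizer states. Classical circuits of size $\mathrm{poly}(q,s)$ can sample a uniform Clifford to within distance $2^{-s}$, invert it, and apply it to a stabilizer state. The states $(|a\rangle\pm|b\rangle)/\sqrt2$ with $a\neq b$ are stabilizer states, as are their tensor products and Pauli images.

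## IV. Main Results

**Theorem 1.** Let $N=3$ and $t=2$, with quantum links between the workers. For every function $\mathbf G$ and every $\kappa\ge 1$, there is a scheme with error $2^{-\kappa}$ and communication $\mathrm{poly}(\ell,\kappa)$. The polynomial does not depend on $\mathbf G$.

**Corollary 1.** There is a three-server quantum PIR scheme for $2^\ell$ entries with error $2^{-\kappa}$ and communication $\mathrm{poly}(\ell,\kappa)$. It needs no prior entanglement, and it is private against any one server that deviates arbitrarily.

For classical links, we need the following kind of locally decodable code.

**Definition 2.** A *parity code* with parameters $L(n)$ and $S(n)\geq n$ consists of a circuit of size $S(n)$ for each $n$. On input $y\in\{0,1\}^n$ and a uniform string $\rho$, it outputs queries $q_1,\dots,q_L$. The distribution of each single query does not depend on $y$. For every $h:\{0,1\}^n\to\{0,1\}$, there are Boolean functions $G_1,\dots,G_L$ such that, for every $y$,
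$$\Pr_\rho\big[G_1(q_1)\oplus\dots\oplus G_L(q_L)=h(y)\big]\ge 2/3 .$$

**Theorem 2.** Suppose that a parity code with $L(n)=O(\log n)$ and $S(n)=n^{O(1)}$ exists. Then, for every fixed $t$, every $N\ge2t-1$, and every $\mathbf G$, there is a classical scheme with error $2^{-\kappa}$ and communication $\mathrm{poly}(\ell,\kappa,N)$. There is also a classical adaptive two-server PIR scheme with communication $\mathrm{poly}(\ell,\kappa)$.

**Remark 2.** Theorem 1 is unconditional. Theorem 2 is a reduction, and we do not prove its hypothesis. Lemma 1 gives $L=n+1$ with polynomial $S$, while [12] gives three queries of quasi-polynomial length. The content of Theorem 2 is that $O(\log\ell)$ servers can be replaced by two at polynomial cost.

**Table I.** Computing an arbitrary function with one curious worker.

| Work | Links | Workers | Communication |
|---|---|---|---|
| [1], [2] | classical | 3 | proportional to circuit size |
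| [6] | classical | $\Theta(\ell/\log\ell)$ | $\mathrm{poly}(\ell)$ |
| [8] | classical | 3 | $2^{\tilde O(\sqrt\ell)}$ |
| [12] | classical | 3 | $2^{O(\log^2\ell)}$ |
| Theorem 1 | quantum | 3 | $\mathrm{poly}(\ell)$ |

## V. Motivating Example

**Example 2.** Let $n=3$. By Lemma 1, $h(y)=a_0\oplus a_1\oplus a_2\oplus a_3$, where each $a_\lambda$ is computed from one point of a random line through $y$. Two points reveal $y$, so worker 1 may be asked for only one of these bits.

The coordinator picks $\lambda\in\mathbb Z_4$ at random, obtains $a_\lambda$, and considers the state
$$\big(|\lambda\rangle+(-1)^{a_\lambda}|\lambda+1\rangle\big)/\sqrt2 .$$
To someone who knows the line but not $\lambda$, this is a mixed state. Its eigenvalues depend only on the parity of all four bits. They are $\tfrac12,\tfrac14,\tfrac14,0$ if $h(y)=0$, and $\tfrac14(1\pm 1/\sqrt2)$, each twice, if $h(y)=1$. The entropies are $1.5$ and about $1.6$ bits.

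Now take many such states, on independent lines, and mask them with a key whose length lies between the two entropy deficits. If $h(y)=1$, the result is nearly maximally mixed and hides $y$. If $h(y)=0$, it lies in a small subspace, which another worker can detect. In this second case, however, that worker can also learn $y$.

To remove this leak, the masked state is sent locked. The label that unlocks it is sent only in superposition, with an amplitude that worker 1 increases in small steps. If $h(y)=1$, nothing is detected, and the amplitude grows to one. If $h(y)=0$, each attempt at detection collapses the superposition, and the label is almost never delivered.

A curious receiver could skip its measurement and let the amplitude grow. We therefore use two receivers. At least one of them is honest, and its measurements keep the amplitude small for both.

## VI. One-Sided Encoding

**Definition 3.** A *sampler* for $h:\{0,1\}^n\to\{0,1\}$ takes $y$, draws a uniform string $\omega$ and some private coins, and outputs an $r$-qubit state. Let $\sigma_{y,\omega}$ be its average over the private coins. Define $Z_y$ by drawing $\omega$, selecting each eigenvalue $\mu$ of $\sigma_{y,\omega}$ with probability $\mu$, and setting $Z_y=-\log\mu$. The sampler has *parameters* $(\eta,\Delta,\beta)$ if $0\le Z_y\le\beta$ and
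$$\mathbb E Z_y\ge\eta+\Delta\ \text{ when } h(y)=1,\qquad \mathbb E Z_y\le\eta-\Delta\ \text{ when } h(y)=0 .$$
Here $0\le\eta\le r$, $0<\Delta\le\beta$, and $\beta\ge1$.

The *cycle sampler* generalizes Example 2. Let $L=2^r$ be the least power of two with $L\ge\max\{4,n+1\}$. Apply Lemma 1 with $T=1$ and $J=L$, index the shares by $\mathbb Z_L$, and put $\omega=\rho_1$. Draw a private uniform $\lambda\in\mathbb Z_L$, set $a_\lambda=G_\lambda(z_\lambda)$, and output $(|\lambda\rangle+(-1)^{a_\lambda}|\lambda+1\rangle)/\sqrt2$. We call $(\lambda,z_\lambda)$ the *query*. It is uniform for every $y$.

**Lemma 2.** The cycle sampler has parameters $(\eta,\,2/L^3,\,3r)$, where $\eta$ depends only on $L$.

Given a sampler and $s\ge1$, put
$$\nu=\big\lceil 8(\beta/\Delta)^2(n+s+1)\big\rceil,\qquad p=\lceil\nu(r-\eta)\rceil .$$
The *one-sided encoding* of $y$ runs the sampler $\nu$ times independently. It then draws a uniform $A\in\mathbb F_2^{2r\nu\times p}$ and a private uniform key $\zeta\in\mathbb F_2^p$, and applies $P(A\zeta)$ to the $r\nu$ qubits. The output is the resulting state $\psi$ and the uniform string $\Omega=(\omega_1,\dots,\omega_\nu,A)$.

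**Theorem 3.** There are projectors $\Pi_\Omega$, not depending on $y$, with the following properties.

1. $\operatorname{rank}\Pi_\Omega\le 2^{r\nu-s}$.
2. If $h(y)=1$, the joint state of $(\Omega,\psi)$ is within distance $2^{-s}$ of a uniform $\Omega$ together with a maximally mixed register.
3. If $h(y)=0$, then $\mathbb E\,\langle\psi|\Pi_\Omega|\psi\rangle\ge1-2^{-s}$.

If all sampled states are computational basis states, then $\psi$ is a basis state and $\Pi_\Omega$ is diagonal.

*Proof.* See Appendix A, which also proves Lemma 2. ∎

## VII. Procedures

In this section, the coordinator holds $y$, the function $h$ is public, and we use the cycle sampler. Worker 1 is the *controller*. Workers 2 and 3 are the *receivers*.

### A. Preparing a Probe

This procedure is classical, and uses fresh randomness each time. To prepare a probe for receiver $i$, the coordinator does the following.

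1. It runs the one-sided encoding of $y$. For each sample, it gives the query to worker 1, who returns $a_\lambda$. It obtains $\Omega$ and a description of the stabilizer state $\psi$.
2. It draws a uniform Clifford $C$ on $r\nu+s$ qubits, and computes $\varphi=C^{-1}(\psi\otimes|0^s\rangle)$.
3. It draws a uniform string $e$, as long as the description $\langle C\rangle$. It also draws a uniform affine map $\tau$ from such strings to $\mathbb F_2^s$.
4. It gives worker 1 the canonical description of $\varphi$ and the *label* $\Lambda^*=(1,e,\tau(e))$. It gives receiver $i$ the values $\Omega$, $\tau$, and $g=\langle C\rangle\oplus e$.

For every $y$, the queries, $\varphi$, and $(e,\tau(e))$ are independent and uniform.

### B. Probing

Worker 1 holds a control qubit $c$.

1. Worker 1 prepares a register $\Phi$ in the state $\varphi$, and a register $\Lambda$ in the all-zero state. Controlled on $c$, it adds $\Lambda^*$ to $\Lambda$ modulo 2. It sends both registers to the receiver.
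2. The receiver measures $\{Q,I-Q\}$, where
$$Q=\sum_{e'}|1,e',\tau(e')\rangle\langle1,e',\tau(e')|\ \otimes\ C_{e'}^\dagger\big(\Pi_\Omega\otimes|0^s\rangle\langle0^s|\big)C_{e'} .$$
The sum is over those $e'$ for which $g\oplus e'$ describes a Clifford $C_{e'}$. In particular, $C_e=C$. The probe *fires* if the outcome is $Q$. The receiver returns $\Lambda$ and the outcome.
3. Controlled on $c$, worker 1 adds $\Lambda^*$ to $\Lambda$ again, and then discards $\Lambda$.

The *ideal probe* is the same procedure with $Q$ replaced by
$$Q'=\begin{cases}0&\text{if }h(y)=1,\\ |\Lambda^*\rangle\langle\Lambda^*|\otimes|\varphi\rangle\langle\varphi|&\text{if }h(y)=0.\end{cases}$$
With an honest controller, an ideal probe does nothing if $h(y)=1$. If $h(y)=0$, it measures $c$ in the computational basis, and fires exactly when $c=1$.

**Lemma 3.** Suppose that the receiver of a probe is honest. Whatever the other workers do in the quantum stage, making this probe ideal changes the final state by a distance of at most $4\cdot2^{-s/2}$.

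*Proof.* See Appendix B. ∎

### C. Testing

A test has $K$ rounds, and uses $K$ probes for each receiver. Let $\theta=\pi/(2K)$. Worker 1 starts with $c=|0\rangle$. In each round, it applies the rotation
$$\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}$$
to $c$, probes worker 2, and then probes worker 3. After the last round, it measures $c$. The result of the test is 1 if $c=1$ and the last probe did not fire. Otherwise it is 0.

With ideal probes and honest workers, the result is exactly $h(y)$. If $h(y)=1$, nothing fires, and the $K$ rotations take $c$ to $|1\rangle$. If $h(y)=0$, the last probe fires whenever the final value of $c$ is 1.

## VIII. The Proposed Algorithm

We first compute a single output bit $f(x)$. Put
$$T=\kappa,\qquad J=\ell T+1,\qquad K=18\ell ,$$
and take the least $s\ge 1$ such that
$$\delta:=10JK\cdot2^{-s/2}\le2^{-\kappa-2}.$$
Let $G_1,\dots,G_J$ be the functions given by Lemma 1 for $f$. Define $h(j,z,b)=G_j(z)\oplus b$, and extend it by zero to all strings of the same length $n$.

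**Algorithm 1.**

1. *Sharing:* The sources share their inputs as in the BGW scheme.
2. *Classical stage:* The coordinator computes the shares $z_1,\dots,z_J$ of $x$ from Lemma 1, and draws independent uniform bits $b_1,\dots,b_J$. For each $j$, it prepares the $2K$ probes of a test for $y_j=(j,z_j,b_j)$.
3. *Quantum stage:* The workers run the $J$ tests in turn.
4. *Reconstruction:* Worker 1 sends the master the parity $W$ of the test results. The coordinator sends it $B=b_1\oplus\dots\oplus b_J$. The master outputs $W\oplus B$.

**Theorem 4.** Algorithm 1 has error at most $2^{-\kappa}$.

*Proof.* There are $2JK$ probes. Treating each Clifford as exactly uniform costs $2^{-s}$ per probe, and Lemma 3 costs $4\cdot2^{-s/2}$. So the honest execution is within distance $\delta$ of one with ideal probes. In that execution, test $j$ returns $G_j(z_j)\oplus b_j$, and Lemma 1 gives $W\oplus B=f(x)$. Since $B$ is uniform, the pair $(W,B)$ depends only on $f(x)$. This proves correctness and privacy at the master. Privacy at the workers is proved in Appendix B. ∎

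### A. Communication Complexity

We have $s=O(\kappa+\log\ell)$, $n=O(\ell\log(2\ell\kappa))$, and $L=O(n)$. By Lemma 2, $\nu=O(L^6r^2(n+s))$. There are $O(\ell^2\kappa)$ probes, and each sends $O((r\nu+s)^2)$ qubits.

The coordinator performs only field arithmetic, linear algebra, and the operations of Fact 2. Its circuit therefore has size $\mathrm{poly}(\ell,\kappa)$, and Fact 1 applies. The function $f$ enters only through the answers of worker 1 and the projectors $\Pi_\Omega$. Both are handled locally.

To compute $\mathbf Y$, we run the algorithm for each of its at most $\ell$ bits, with fresh randomness. The analysis applies to all the tests together, with each error term multiplied by at most $\ell$. Replacing $\kappa$ by $\kappa+\lceil\log\ell\rceil$ proves Theorem 1.

For Corollary 1, let $f$ be the database. The client acts as the coordinator, the master, and the controller. Server 1 only answers queries, which are uniform, and it receives nothing else. Servers 2 and 3 are the receivers, and their privacy proof is unchanged.

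## IX. Extension: Classical Links

We now prove Theorem 2. Take a parity code for $h$. We may assume that $L$ is even, by adding a query whose answer is always zero. Write $a=(G_\lambda(q_\lambda))_{\lambda\in[L]}$.

The *bit sampler* draws $\omega=(\rho,v)$, where $v\in\mathbb F_2^L$ is uniform among the vectors of even weight. It then draws a private uniform $\lambda\in[L]$, and outputs the bit $a_\lambda\oplus v_\lambda$. It needs only the query $(\lambda,q_\lambda)$, whose distribution does not depend on $y$.

**Lemma 4.** The bit sampler has $r=1$ and parameters $(\eta,\ 2^{-L}/(3L^2),\ \log L)$, where $\eta$ depends only on $L$.

*Proof.* See Appendix C. ∎

By Theorem 3, every $h$ now has a classical one-sided encoding $M=(\Omega,\psi)$ of length $\mathrm{poly}(S(n),2^{L(n)},s)$. There is also a set $\mathcal S$ of density at most $2^{-s}$ such that, up to error $2^{-s}$, the string $M$ is uniform when $h(y)=1$ and lies in $\mathcal S$ when $h(y)=0$.

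*Two workers suffice for the evaluation.* We encode twice, in such a way that the second encoding hides exactly the case that the first one leaks. Worker 1 answers all queries.

1. The coordinator draws a uniform bit $b$. It computes an encoding $M_1$ of $(x,b)$ for the function $w=f(x)\oplus b$. Let $\mathcal S_1$ be the associated set.
2. It computes an encoding $M_2$ of $M_1$ for the indicator function of $\mathcal S_1$. Let $\mathcal S_2$ be the associated set.
3. Worker 2 receives $M_2$, and returns 1 exactly when $M_2\in\mathcal S_2$. The coordinator adds $b$ to this bit.

The following statements hold up to error $O(2^{-s})$. If $w=0$, then $M_1\in\mathcal S_1$. Hence $M_2$ is uniform, and lies outside $\mathcal S_2$. If $w=1$, then $M_1$ is uniform, and lies outside $\mathcal S_1$. Hence $M_2\in\mathcal S_2$, and $M_2$ is distributed as the encoding of a uniform string.

In both cases worker 2 returns $w$, and its view depends only on $w$, which is a uniform bit. Each query to worker 1 has a fixed distribution given all earlier ones, so its view is independent of $x$. Under the hypothesis of Theorem 2, both encodings have circuits of polynomial size, given the answers. With the client as the coordinator, this is the claimed two-server PIR scheme.

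*More curious workers.* We show by induction on $u\ge2$ that $u$ workers can evaluate any function for the coordinator, privately against any $u-1$ of them. Run the scheme above, but let workers $2,\dots,u$ evaluate the indicator of $\mathcal S_2$ at $M_2$ by the scheme for $u-1$ workers.

If a coalition omits worker 1, its view is a randomized function of $M_2$, which hides $x$. If it contains worker 1, it contains at most $u-2$ of the others. Their view is then close to a fixed distribution, conditioned on $M_2$ and on everything before it. So the coalition learns only the queries.

For fixed $u$, the size remains polynomial and the error is $O(2^{-s})$. Take $u=t$, apply Fact 1, and repeat for each output bit. This proves Theorem 2. ∎

## X. Conclusion and Discussion

We showed that, over quantum links, three workers can compute any function privately with communication polynomial in the input length. In this model, the circuit size of the function places no constraint on the communication.

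The result has limits. Theorem 1 tolerates one curious worker, its privacy is statistical, and its polynomial has a large degree. Local computation may be exponential, and the storage limit of [1] is not enforced.

The classical bound remains conditional. Lemmas 2 and 4 locate the difference between the two models. One sample carries the parity of $L$ bits with an entropy gap of order $L^{-3}$ in a quantum state, but our classical sampler achieves only $2^{-O(L)}$. Closing this gap, and tolerating a constant fraction of curious workers at polynomial cost, are the natural next steps.

## Appendix A: Proofs of Lemma 2 and Theorem 3

**Proof of Lemma 2.** Fix $y$ and $\omega$, and let $w=h(y)=\bigoplus_\lambda a_\lambda$. Define the unitary $V$ by $V|\lambda\rangle=(-1)^{a_\lambda}|\lambda+1\rangle$. Averaging over $\lambda$ gives
$$\sigma_{y,\omega}=\frac1L\Big(I+\frac{V+V^\dagger}{2}\Big).$$
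The characteristic polynomial of $V$ is $z^L-(-1)^w$. So the eigenvalues of $\sigma_{y,\omega}$ are
$$\frac{1+\cos\vartheta_j}{L},\qquad \vartheta_j=\frac{\pi(2j+w)}{L},\qquad j\in\mathbb Z_L .$$
Every nonzero eigenvalue is at least $(1-\cos(\pi/L))/L\ge2/L^3$. Hence $0\le Z_y\le3r$.

In nats, the entropy is $E_w=\ln L-\frac1L\sum_jF(\vartheta_j)$, where $F(\vartheta)=(1+\cos\vartheta)\ln(1+\cos\vartheta)$. We multiply the Fourier series
$$\ln(1+\cos\vartheta)=-\ln2+2\sum_{i\ge1}\frac{(-1)^{i+1}}{i}\cos i\vartheta$$
by $1+\cos\vartheta$. This gives $F(\vartheta)=\sum_{i\ge0}c_i\cos i\vartheta$, with
$$c_i=\frac{2(-1)^i}{i(i^2-1)}\qquad(i\ge2).$$
The series converges absolutely and $F$ is continuous, so equality holds everywhere.

The average of $\cos i\vartheta_j$ over $j$ is $(-1)^{uw}$ if $i=uL$, and is zero otherwise. Since $L$ is even, $c_{uL}>0$ for $u\geq1$. Therefore
$$E_1-E_0=2\sum_{u\text{ odd}}c_{uL}\ge2c_L\ge 4/L^3 .$$
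The gap in bits is larger still. Take $\eta$ to be the midpoint of the two entropies in bits. ∎

**Proof of Theorem 3.** Put $D=2^{r\nu}$ and $\sigma=\bigotimes_i\sigma_{y,\omega_i}$. Draw the $\omega_i$, and then select each eigenvalue $\mu$ of $\sigma$ with probability $\mu$. Then $-\log\mu$ is a sum of $\nu$ independent copies of $Z_y$. By Hoeffding's inequality, it deviates from its mean by at least $\nu\Delta/2$ in a given direction with probability at most
$$\varepsilon_0=\exp\big(-\nu\Delta^2/(2\beta^2)\big)\le2^{-s-2}.$$
The choice of $\nu$ also gives $\nu\Delta/4\ge n+s+1$.

Let $R_y$ be the span of the eigenvectors of $\sigma$ with eigenvalue at least $2^{-\nu(\eta-\Delta/2)}$. Its dimension is at most $2^{\nu(\eta-\Delta/2)}$. Let $\Pi_\Omega$ project onto the span of all the spaces $P(A\zeta)R_y$, over $y\in\{0,1\}^n$ and $\zeta\in\mathbb F_2^p$. Then
$$\operatorname{rank}\Pi_\Omega\le2^{n+p+\nu(\eta-\Delta/2)}\le D\,2^{n+1-\nu\Delta/2}\le D\,2^{-s},$$
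which is property 1. If $h(y)=0$, the expected weight of $\sigma$ on $R_y$ is at least $1-\varepsilon_0$. This gives property 3.

Now let $h(y)=1$. Write $\sigma=\sigma'+\sigma''$, where $\sigma'$ is the part with eigenvalues at most $2^{-\nu(\eta+\Delta/2)}$. Then $\mathbb E\operatorname{tr}\sigma''\le\varepsilon_0$.

Let $\mathcal T_A$ be conjugation by $P(A\zeta)$, averaged over $\zeta$. It fixes each Pauli operator that commutes with those given by all $p$ columns of $A$, and maps every other Pauli operator to zero. A fixed nonidentity Pauli operator survives with probability $2^{-p}$. Expanding $\sigma'$ in the orthogonal Pauli basis gives
$$\mathbb E_A\big\|\mathcal T_A(\sigma')-\operatorname{tr}(\sigma')I/D\big\|_2^2\le2^{-p}\operatorname{tr}(\sigma'^2)\le2^{-p-\nu(\eta+\Delta/2)} .$$
Since $\|\cdot\|_1\le\sqrt D\,\|\cdot\|_2$, we obtain
$$\mathbb E\,\big\|\mathcal T_A(\sigma)-I/D\big\|_1\le2^{-\nu\Delta/4}+2\varepsilon_0\le2^{-s}.$$
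This is property 2.

Finally, if the samples are basis states, each $R_y$ is a coordinate subspace. Pauli operators permute basis states up to phase, so the last claim follows. ∎

## Appendix B: Proof of Privacy in Theorem 4

By Fact 1, a worker's view of the classical stage reduces to the values it receives from the coordinator. We treat the Cliffords as exactly uniform, at the cost already included in $\delta$.

**Proof of Lemma 3.** Fix all the classical randomness of the setup. Let $\xi$ be a purification of the state just before the measurement. It depends on the randomness of this probe only through the queries, $\varphi$, and $\Lambda^*$, because the receiver is honest.

View the two measurements as isometries that record the outcome. Their outputs on $\xi$ differ in norm by $\sqrt2\,\|(Q-Q')\xi\|$. So it suffices to prove
$$\mathbb E\|(Q-Q')\xi\|^2\le7\cdot2^{-s},$$
since Jensen's inequality then bounds the distance by $\sqrt{14}\cdot2^{-s/2}$. Both $Q$ and $Q'$ are block diagonal in the basis of $\Lambda$, so we can bound the blocks separately.

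*Blocks other than $\Lambda^*$.* Here $Q'$ vanishes. The operator $Q$ vanishes too, except on blocks $(1,e',\tau(e'))$ with $e'\ne e$. Given $e$ and $\tau(e)$, the value $\tau(e')$ is uniform and independent of $\xi$. These blocks therefore contribute at most $2^{-s}$ in expectation.

*The block $\Lambda^*$.* Write this component of $\xi$ as $\varphi\otimes\xi'+\xi^\perp$, where $\xi^\perp$ is orthogonal to $\varphi$ on the register $\Phi$.

We have $C\varphi=\psi\otimes|0^s\rangle$ up to phase. Hence the squared norm of $Q-Q'$ applied to the first part is at most $\langle\psi|\Pi_\Omega|\psi\rangle$ if $h(y)=1$, and at most $1-\langle\psi|\Pi_\Omega|\psi\rangle$ if $h(y)=0$. By Theorem 3, its expectation is at most $2\cdot2^{-s}$.

On $\xi^\perp$, the operator $Q'$ vanishes, and $Q$ is dominated by $C^\dagger(I\otimes|0^s\rangle\langle0^s|)C$. Condition on $\varphi$ and $\psi$. Then $C$ is uniform among the Cliffords that map $\varphi$ to $\psi\otimes|0^s\rangle$, and it is independent of $\xi$. So the average
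$$R=\mathbb E\big[C^\dagger(I\otimes|0^s\rangle\langle0^s|)C\big]$$
commutes with every Clifford that fixes $\varphi$ up to phase.

Change basis by a Clifford so that $\varphi=|0\cdots0\rangle$. The Cliffords fixing $\varphi$ include all $Z$-type Pauli operators and all invertible linear maps on basis strings. Thus $R$ is diagonal, and is constant on the nonzero strings. It equals 1 on $\varphi$ and has trace $2^{r\nu}$, so this constant is
$$\frac{2^{r\nu}-1}{2^{r\nu+s}-1}\le2^{-s}.$$

Using $\|u+u'\|^2\le2\|u\|^2+2\|u'\|^2$, the block $\Lambda^*$ contributes at most $6\cdot2^{-s}$. The total is at most $7\cdot2^{-s}$. ∎

For the rest of the proof, let $w_j=h(y_j)=G_j(z_j)\oplus b_j$. For every $x$, the bits $w_j$ are uniform, mutually independent, and independent of $z_1,\dots,z_J$.

**Worker 1 is curious.** Both receivers are honest, so we make all probes ideal, at a total cost of at most $\delta$. The view of worker 1 can then be generated from the queries, the states $\varphi$, the labels, and the bits $w_j$. Their joint distribution does not depend on $x$. So the views for two inputs are within distance $2\delta$.

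**A receiver is curious.** Call it $i$. The controller and the other receiver are honest. We make the probes of the honest receiver ideal, and consider the two kinds of tests.

*Tests with $w_j=1$.* The ideal probes do nothing. For a probe addressed to $i$, the quantum stage uses only $(e,g,\tau,\Omega)$ and the register $\Phi$. The triple $(C,e,\tau)$ is independent of $(\Omega,\psi)$. By property 2 of Theorem 3, we may replace $\psi$ by a maximally mixed state, at a cost of $2^{-s}$ per probe. After this replacement, the test does not depend on $y_j$.

*Tests with $w_j=0$.* In each round, the ideal probe measures $c$ in the computational basis. In the probe addressed to $i$, the qubit $c$ stays with worker 1 and serves only as a control in that basis. Whatever $i$ does, that probe therefore commutes with the measurement. We may move the measurement to the moment just after the rotation.

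Consequently, $c$ is a classical bit that flips with probability $\sin^2\theta$ in each round. The flips are independent of the inputs and of the strategy of $i$, so we may draw them in advance. Call the test *exposed* if a flip occurs. This has probability at most
$$K\sin^2\theta\le\frac{\pi^2}{4K}\le\frac3K .$$

If the test is not exposed, every register $\Lambda$ sent to $i$ is all zero, and the labels are never used. Then $g=\langle C\rangle\oplus e$ is uniform and independent of $C$. Since $C$ is uniform, $\Phi$ is maximally mixed and independent of $(\Omega,\tau,g)$. So an unexposed test does not depend on $y_j$ either.

*Combining the tests.* The replacements above cost at most $\delta$ in total. Draw the flips for all $J$ tests, ignoring them when $w_j=1$, and let $\mathcal E$ be the set of tests with a flip. The view of $i$ can be generated from the flips, the bits $w_1,\dots,w_J$, and the shares $z_j$ for $j\in\mathcal E$. Indeed, for these $j$, the remaining part of $y_j$ is $b_j=w_j\oplus G_j(z_j)$.

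If $|\mathcal E|\le T$, these shares are independent and uniform by Lemma 1, so the view does not depend on $x$. Since $J\le\ell(T+1)$ and $K=18\ell$,
$$\Pr[\,|\mathcal E|>T\,]\le\binom J{T+1}\Big(\frac3K\Big)^{T+1}\le\Big(\frac{3\exp(1)\,\ell}{K}\Big)^{T+1}\le2^{-\kappa-1}.$$
The views for two inputs are therefore within distance $2\delta+2^{-\kappa-1}\le2^{-\kappa}$. ∎

## Appendix C: Proof of Lemma 4

Given $\omega$, the output bit equals 1 with probability $u/L$, where $u$ is the weight of $a\oplus v$. Hence $0\le Z_y\le\log L$.

Given $\rho$, the vector $a\oplus v$ is uniform among the vectors with the same parity as $a$. Let $E_0$ and $E_1$ be the averages of the binary entropy of $u/L$, in nats, over the even and odd vectors. This entropy equals
$$\ln L-\frac{u\ln u+(L-u)\ln(L-u)}{L}.$$
Since $L$ is even, the two terms in the numerator contribute equally to the alternating sum. Therefore
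$$E_1-E_0=\frac{2^{2-L}}{L}\sum_{u=0}^L(-1)^u\binom Lu\,u\ln u .$$

For $u\ge0$, we have
$$u\ln u=\int_0^\infty\frac{\exp(-uz)-1+u(1-\exp(-z))}{z^2}\,dz ,$$
because both sides vanish at $u=0$ and $u=1$, and both have second derivative $1/u$. The alternating sum annihilates affine functions of $u$. It therefore equals
$$\int_0^\infty\frac{(1-\exp(-z))^L}{z^2}\,dz\ \ge\ \int_{\ln 2L}^\infty\frac{dz}{2z^2}=\frac1{2\ln 2L}\ \ge\ \frac1{2L}.$$
Thus $E_1-E_0\ge2^{1-L}/L^2$.

The vector $a$ has odd parity with probability at least $2/3$ if $h(y)=1$, and at most $1/3$ if $h(y)=0$. Take $\eta$ to be the midpoint of $E_0$ and $E_1$, expressed in bits. Then $\mathbb EZ_y$ lies on the required side of $\eta$, at distance at least $(E_1-E_0)/6\ge2^{-L}/(3L^2)$. ∎
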